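# A maximum principle and a Liouville theorem for large solutions of NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We treat mass subcritical NLS in 1D without symmetry, and radial solutions in 2D and 3D. We show that the ground state is the most localized of all the solutions having its mass. It has the least mean variance, the largest mean $L^r$ norms for $2<r\le 2+6/d$, and the fastest exponential decay that holds uniformly in time. A solution which decays as fast as the ground state, or in 1D almost as fast, is a solitary wave. There is no smallness assumption, no spectral hypothesis and no Fermi Golden Rule.

## §1 Introduction

This paper concerns finite energy solutions, of arbitrary size, of
$$iu_t+\Delta u+\beta(|u|^2)u=0,\qquad (t,x)\in\mathbb R\times\mathbb R^d. \tag{1.1}$$
The hypotheses are the following.

**(H1)** $\beta\in C^0([0,\infty))\cap C^1((0,\infty))$ is real, $\beta(0)=0$, and $|\tau\beta'(\tau)|\le C\tau^\sigma$ on $(0,1]$ for some $\sigma>0$.

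**(H2)** One of two cases holds:

- (a) $d=1$ and $\beta'(\tau)/\tau$ is strictly decreasing;
- (b) $d\in\{2,3\}$, $\beta(\tau)=\tau^\sigma$ with $0<\sigma<2/d$, and only radial solutions are considered.

**(H3)** $\omega>0$ and $\phi_\omega\in H^1$ is a positive radial solution of $\Delta\phi-\omega\phi+\beta(\phi^2)\phi=0$.

Case (a) contains all the powers $|u|^{p-1}u$ with $1<p<5$. It also contains $\beta(\tau)=\tau\pm\tau^2$, $\tau/(1+\tau)$ and $\tau^2-\tau^3$.

Solutions are continuous in time with values in $H^1$. Those with $\|u(0)\|_2\le\|\phi_\omega\|_2$ are global and bounded in $H^1$, by Theorem 2.1. Among them are the solitary waves
$$e^{i\gamma+i(\omega-c^2/4)t+icx/2}\phi_\omega(x-ct-y), \tag{1.2}$$
where $c=y=0$ in case (b). The *decay rate* $\kappa(u)$ of a solution is the supremum of the $\kappa\ge0$ such that
$$\sup_{t\ge0}\int e^{2\kappa|x-x(t)|}|u(t,x)|^2dx<\infty \tag{1.3}$$
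for some function $x(t)$, with $x(t)\equiv0$ in case (b). The waves (1.2) have decay rate $\sqrt\omega$.

**Theorem 1.1.** *Assume (H1)–(H3), and let $u$ solve (1.1).*

1. *If $0<\|u(0)\|_2\le\|\phi_\omega\|_2$ and $\kappa(u)\ge\sqrt\omega$, then $u$ has the form (1.2).*
2. *If $d=1$, there is $\kappa_*<\sqrt\omega$, depending only on $\beta$ and $\omega$, such that $u$ has the form (1.2) whenever $\|u(0)\|_2=\|\phi_\omega\|_2$ and $\kappa(u)>\kappa_*$.*

Neither the energy of $u$ nor the size of the supremum in (1.3) is restricted. The next theorem assumes no localization at all. Put
$$\operatorname{Var}(v)=\inf_y\int|x-y|^2|v|^2dx,\qquad \operatorname{dev}(v)=\inf_y\big\||v|-\phi_\omega(\cdot-y)\big\|_2 .$$

**Theorem 1.2.** *Assume (H1)–(H3), and let $u$ be any solution with $\|u(0)\|_2=\|\phi_\omega\|_2$.*

1. *For $2<r\le2+6/d$,*
$$\limsup_{T\to\infty}\frac1T\int_0^T\|u(t)\|_r^r\,dt\le\|\phi_\omega\|_r^r .$$
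*Equality implies $\liminf_{T\to\infty}\frac1T\int_0^T\operatorname{dev}(u(t))\,dt=0$.*
2. *We have*
$$\liminf_{T\to\infty}\frac1T\int_0^T\operatorname{Var}(u(t))\,dt\ge\operatorname{Var}(\phi_\omega),$$
*with equality if and only if $u$ has the form (1.2).*

For solutions which radiate, Theorem 1.1 gives a criterion of local convergence to ground states.

**Corollary 1.3.** *Assume (H1)–(H3). Let $u$ be a solution of any mass, bounded in $H^1$ for $t\ge0$. Let $x(t)$ be Lipschitz, and zero in case (b). Suppose that, for some $C$, all $R$ and all $x\ne0$,*
$$\limsup_{t\to\infty}\|u(t,\cdot+x(t))\|_{L^2(|x|<R)}\le\|\phi_\omega\|_2,\qquad \limsup_{t\to\infty}|u(t,x+x(t))|\le Ce^{-\sqrt\omega|x|}.$$
*Then each weak limit of $u(t,\cdot+x(t))$ as $t\to\infty$ is either $0$ or the initial value of a wave (1.2).*

The theory of asymptotic stability for (1.1) goes back to Soffer & Weinstein [SW] and Buslaev & Perelman [BP]. In 1D, Cuccagna [C] treats small even $H^1$ perturbations under spectral hypotheses and a Fermi Golden Rule (FGR). Martel [M1–2] and Cuccagna & Maeda [CM1–2] reach cubic and other low powers by virial methods. These results hold near the ground state and depend on the spectrum of the linearization.

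For generalized KdV equations, Martel & Merle [MM] derived asymptotic stability from two facts: limit profiles decay exponentially, and exponentially localized solutions near a soliton are solitons. Theorem 1.1 is a large data version of the second fact for NLS. It allows any number of internal modes, and also threshold resonances.

We do not prove the first fact, so we obtain neither unconditional asymptotic stability nor soliton resolution. Under (H1)–(H3) alone the required decay is false. The bound states of $N\ge2$ solitons of the cubic equation [ZS] have $\kappa(u)=\min\sqrt{\omega_j}$, while the ground state of the same mass has $\sqrt\omega=\sum\sqrt{\omega_j}$. Subcriticality is also needed: for $d=1$ and $p\ge5$, ground states of larger frequency violate Theorem 1.1(1).

The closest earlier result known to us is by Escauriaza, Kenig, Ponce & Vega [EKPV]. They show that uniform exponential decay at a large enough rate, depending on the size of the potential, forces a solution to vanish. For (1.1), Theorem 1.1 gives the exact rate in terms of the mass and identifies the extremal solutions. Breathers are excluded under other kinds of assumptions by Alejo & Corcho [AC], through virial identities, and by Comech [Co], when the time spectrum is compact.

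The proof uses a virial functional whose weight is a function of the mass lying to the right of $x$. When this mass is taken as the space variable, the phase of $u$ disappears from the derivative of the functional, and what remains is convex in the cube of the density. The time average of that cube therefore satisfies a *linear* elliptic inequality, to which we apply the maximum principle.

Several ingredients have precedents. A weight linear in the mass gives the 1D interaction Morawetz identity of [CGT, PV]. Other multipliers built from the cumulative mass were used for blow up by Yang [Y]. The mass variable appears in variational inequalities in [BL], and the role of concavity is as in Brezis & Oswald [BO]. We have not found the averaged inequality, or Theorems 1.1 and 1.2, in the literature.

We write $\phi=\phi_\omega$ and
$$F(\tau)=\int_0^\tau\beta,\qquad P(\tau)=\tau\beta(\tau)-F(\tau),\qquad E(v)=\int\big(|\nabla v|^2-F(|v|^2)\big)dx .$$
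Thus $P'(\tau)=\tau\beta'(\tau)$. We use freely the standard $H^1$ theory [Ca]: conservation laws, local Strichartz bounds, weak continuity of the flow, and the variance identity.

## §2 Mass variable, virial identity and set up

We need the variational characterization of $\phi$.

**Theorem 2.1.** *If $\|v\|_2\le\|\phi\|_2$, then $\|v\|^2_{H^1}\le C(1+|E(v)|)$ and $E(v)\ge E(\phi)$. If $\|v_k\|_2\le\|\phi\|_2$ and $E(v_k)\to E(\phi)$, then $\inf_{\gamma,y}\|v_k-e^{i\gamma}\phi(\cdot-y)\|_{H^1}\to0$.*

In case (b) this is classical [CL, Kw]. Case (a) is proved in Appendix A.

Call $v\in H^1$ *admissible* if $0<\|v\|_2\le\|\phi\|_2$ in case (a), and if $v$ is radial with $\|v\|_2=\|\phi\|_2$ in case (b). Let $J=\mathbb R$ in case (a). In case (b) let $J=(0,\infty)$, and let $x\in J$ denote the radius. Put $c_d=(d-1)(3-d)/4$, which is nonnegative for $d\le3$, and
$$Y(s)=s^{d-1}\phi^2(s),\qquad M=\int_JY,\qquad m(s)=M-\int_s^\infty Y .$$
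Since $Y'/Y\to-2\sqrt\omega$ as $s\to+\infty$, we have $\int_s^\infty Y\approx Y(s)$ and $\int_1^sY^{-1}\approx Y(s)^{-1}$ there. In case (a), $Y$ is even.

To an admissible $v$ we associate
$$w=x^{\frac{d-1}2}v,\qquad \rho=|w|^2,\qquad \mu(x)=M-\int_x^\infty\rho,$$
$$N(x)=x^{d-1}P(|v|^2)+\int_x^\infty\Big[(d-1)y^{d-2}P(|v|^2)+2c_dy^{-3}\rho\Big]dy .$$
For $d=1$ this is $N=P(\rho)$. For $v=\phi$ we write $N_\phi$. The momentum law (B.1) for the standing wave gives
$$N_\phi=-\tfrac12Y(\log Y)''. \tag{2.1}$$

Let $X(s)$ be the least $x$ with $\mu(x)=m(s)$. So $v$ has as much mass to the right of $X(s)$ as $\phi$ has to the right of $s$. Set
$$\theta(s)=\frac{\rho(X(s))}{Y(s)},\qquad \nu(s)=N(X(s)),$$
and $\eta(s)=s/X(s)$ in case (b), $\eta=1$ in case (a). In case (a), if $m(s)\le M-\|v\|_2^2$, we leave $X$ undefined and put $\theta=\nu=0$.

The map $X$ carries $Y\,ds$ to $\rho\,dx$, and $\rho_x=0$ a.e. on $\{\rho=0\}$. Hence
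$$(Y\theta)_s=Y\,\frac{\rho_x}{\rho}(X),\qquad X(s)-X(s')\ge\int_{s'}^s\frac1\theta\ge\int_{s'}^s\Big(1+\frac{1-\theta^3}3\Big)\quad(s'<s). \tag{2.2}$$
The first inequality is an equality if $\theta>0$ on $[s',s]$. The second is the convexity of $\tau^{-1/3}$.

Suppose $\|v\|_{H^1}\le L$. In case (b), Sobolev embedding keeps $X(s)$ away from $0$ when $s$ is away from $0$. Since $\rho_x^2/\rho\le4|w_x|^2$, on compact subsets of $J$ the function $\theta$ is bounded in $H^1$, and $\eta,\nu$ are bounded, in terms of $L$ only. Moreover, for large $|s|$,
$$\theta\le CY^{-1/2},\qquad \nu\le CY(1+\theta),\qquad N_\phi\ge0. \tag{2.3}$$
The first bound comes from $\rho(x)\le2\|w\|_{L^2(x,\infty)}\|w_x\|_{L^2(x,\infty)}$ and its analogue at $-\infty$. The second holds because $v$ is bounded in the region concerned. For the third, in case (a), $\beta(\phi^2(0))\ge\omega$, so $\beta'$ is positive somewhere, and therefore near $0$.

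We now express subcriticality as concavity of $\nu$ in $\theta^3$.

*Case (a).* The derivative of $\tau\mapsto P(Y\tau^{1/3})$ is $\frac13Y^3\beta'(\varrho)/\varrho$ with $\varrho=Y\tau^{1/3}$. So this function is strictly concave, and
$$\nu=N_\phi-K(1-\theta^3)-D,\qquad Kz:=\tfrac13Y^2\beta'(Y)z. \tag{2.4}$$
Here $D\ge0$ is a continuous function of $(s,\theta)$ which vanishes only at $\theta=1$. Evaluating at $\theta=0$ shows that $q:=N_\phi-K1$ is positive.

*Case (b).* Put $a_0=s^{d-1}P(\phi^2)$, $a_1=(d-1)s^{d-2}P(\phi^2)$ and $a_2=2c_ds^{-3}Y$. Since $|v(X)|^2=\phi^2\theta\eta^{d-1}$,
$$\nu=a_0\theta^{\sigma+1}\eta^{(d-1)\sigma}+\int_s^\infty\big(a_1\theta^\sigma\eta^{(d-1)\sigma+1}+a_2\eta^3\big). \tag{2.5}$$
To each monomial we can apply Young's inequality
$$\theta^{\alpha_1}\eta^{\alpha_2}\le1-\tfrac{\alpha_1}3(1-\theta^3)-\tfrac{\alpha_2}3(1-\eta^3),\qquad \alpha_i\ge0,\quad \alpha_1+\alpha_2\le3. \tag{2.6}$$
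Let $D$ be $a_0$ times the difference of the two sides of (2.6) for the first monomial. Since $1+d\sigma<3$, $D$ vanishes only at $\theta=\eta=1$. With $Hz(s)=\frac1s\int_0^sz$, define the order preserving operator
$$Kz=a_0\Big(\tfrac{\sigma+1}3z+\tfrac{(d-1)\sigma}3Hz\Big)+\int_s^\infty\Big[a_1\Big(\tfrac\sigma3z+\tfrac{(d-1)\sigma+1}3Hz\Big)+a_2Hz\Big].$$
Then $q:=N_\phi-K1=\frac{2-d\sigma}3\big(a_0+\int_s^\infty a_1\big)$.

In both cases $q$ has a positive lower bound on each bounded subset of $J$.

**Lemma 2.2.** *For all $\epsilon,L>0$ there is $0\le g\in C_c^\infty(J)$ such that $\operatorname{dev}(v)\le\epsilon+\int gD\,ds$ for every admissible $v$ with $\|v\|_{H^1}\le L$.*

*Proof.* Otherwise, since dev is bounded, there are such $v_k$ with $\operatorname{dev}(v_k)\ge\epsilon$ and $D_k\to0$ in $L^1_{loc}$. Then $\eta_k\to1$ locally in measure and, by equicontinuity, $\theta_k\to1$ locally uniformly.

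By the equality case in (2.2), $X_k(s)-y_k\to s$ locally uniformly, where $y_k=X_k(0)$ in case (a) and $y_k=0$ in case (b). Since $\rho_k(X_k)=Y\theta_k$, we get $|v_k(\cdot+y_k)|\to\phi$ locally uniformly in $J$. The convergence holds in $L^2$ because $\|v_k\|_2\le\|\phi\|_2$. This is a contradiction. ∎

For an admissible solution $u$ we apply this notation to $v=u(t)$.

**Lemma 2.3.** *Let $g\in C_c^\infty(J)$, and define $\Phi$ by $\Phi(m(s))=\int_{\inf J}^sg$, extended by constants outside $(0,M)$. Then $I(t)=\int_J\Phi(\mu)\operatorname{Im}(\bar ww_x)\,dx$ is bounded, and*
$$\dot I=\int_J\Big\{g\big(Y\theta\theta_s^2+N_\phi\theta^3-\nu\big)-\tfrac16(Yg')'\theta^3\Big\}ds. \tag{2.7}$$

*Proof.* In case (b), $\Phi(\mu)$ vanishes on a fixed neighborhood of $x=0$. So in both cases $I$ is bounded. In Appendix B we show that
$$\dot I=\int_J\Big\{\Phi'(\mu)(\rho_x^2-\rho N)+\tfrac12\Phi''(\mu)\rho^2\rho_x\Big\}dx. \tag{2.8}$$
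Let $\ell=Y'/Y$. Then $\Phi'(m(s))=g/Y$ and $\Phi''(m(s))=(g'-\ell g)/Y^2$, while $(\rho_x/\rho)(X)=\ell\theta+\theta_s$ by (2.2). In the variable $s$ the integrand of (2.8) becomes
$$gY\big(\theta\theta_s^2+\tfrac32\ell\theta^2\theta_s+\tfrac12\ell^2\theta^3\big)+\tfrac12g'Y\big(\ell\theta^3+\theta^2\theta_s\big)-g\nu .$$
Integrate by parts the two terms containing $\theta^2\theta_s$, and use $N_\phi=\frac12Y\ell^2-\frac12Y''$. ∎

## §3 Estimates for time averages

Let $u$ be an admissible solution with $\|u(t)\|_{H^1}\le L$, and let $T_k\to\infty$. We write
$$\langle f\rangle=\lim_k\frac1{T_k}\int_0^{T_k}f\,dt ,$$
where for functions of $(t,s)$ the limit is weak\* in $L^\infty_{loc}(J)$. Only finitely many $f$ will occur, and we pass to a subsequence along which all these limits exist. For $f=\theta^3$ the convergence is locally uniform. Put
$$\zeta=\langle\theta^3\rangle^{1/3},\qquad z=1-\zeta^3 .$$
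The aim of this section is to prove $z\ge0$.

By Cauchy–Schwarz, the square of $\partial_s\big(\frac1T\int_0^T\theta^3dt\big)^{1/2}$ is at most $\frac9{4T}\int_0^T\theta\theta_s^2dt$. Average (2.7) with $g\ge0$ and use weak lower semicontinuity. We obtain $\zeta^{3/2}\in H^1_{loc}$ and, in distributions,
$$\tfrac16\big(Y(\zeta^3)'\big)'\ge\tfrac49Y\big((\zeta^{3/2})'\big)^2+N_\phi\zeta^3-\langle\nu\rangle. \tag{3.1}$$
On the open set $\{\zeta>0\}$ this reads
$$\tfrac12(Y\zeta')'\ge\zeta^{-2}\big(N_\phi\zeta^3-\langle\nu\rangle\big). \tag{3.2}$$

**Lemma 3.1.** *We have $\zeta(s)\le C(1+|s|)$ on $J$.*

*Proof.* Take $s_1$ so large that (2.3) and $Y'\le-\sqrt\omega\,Y$ hold for $s\ge s_1$. Since $\langle\theta\rangle\le\zeta$, (3.2) gives $(Y\zeta')'\ge-CY$ where $s>s_1$ and $\zeta>1$. Consider
$$f=\zeta-C_1s-\epsilon\int_{s_1}^sY^{-1}.$$
For $C_1$ large, independent of $\epsilon$, we have $f(s_1)<0$, and $(Yf')'>0$ wherever $f>0$. Also $f\to-\infty$, because $\zeta\le CY^{-1/2}$. So $f$ has no positive maximum, and $f\le0$. Let $\epsilon\to0$. The end $-\infty$ in case (a) is the same. It remains to bound $\zeta$ near $s=0$ in case (b).

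Let $d=3$. Then $w$ is bounded in $H^1_0(0,\infty)$, so $\rho\le C\min(1,x,\sqrt\mu)$. As $\sigma<1$, it follows that $N\le C$, and also $\zeta\le Cs^{-1/2}$ near $0$. By (2.1), $N_\phi\to\phi^2(0)$ as $s\to0$. So on some interval $(0,s_2]$, (3.2) gives $(Y\zeta')'>0$ wherever $\zeta$ is large. Comparison with $C_2+\epsilon\int_s^{s_2}Y^{-1}$, which grows like $\epsilon/s$, shows that $\zeta$ is bounded.

Let $d=2$. Splitting the integral at $y=\sqrt\mu/\|u\|_\infty$ gives $\int_0^x|u|^2dy\le2\|u\|_\infty\sqrt\mu$. Hence
$$\rho(x)=\int_0^x\big(|u|^2+2y\operatorname{Re}\bar uu_y\big)dy\le C(1+\|u(t)\|_\infty)\sqrt{\mu(x)} .$$
So $\theta\le C(1+\|u(t)\|_\infty)$ for $s\le1$. The local Strichartz estimates bound $u$ in $L^4((T,T+1),W^{1,4})$ uniformly in $T$, and $W^{1,4}\subset L^\infty$. So $\zeta$ is bounded near $0$. ∎

**Lemma 3.2.** *In distributions on $J$,*
$$\mathcal Lz:=-\tfrac16(Yz')'+N_\phi z-Kz\ge\langle D\rangle\ge0. \tag{3.3}$$

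*Proof.* By (3.1) it suffices to show $\langle\nu\rangle\le N_\phi-Kz-\langle D\rangle$. In case (a) this is (2.4).

In case (b), $X(s)\ge\int_\epsilon^s\theta^{-1}$ and Jensen's inequality give $\eta^3\le s^3(s-\epsilon)^{-4}\int_\epsilon^s\theta^3$. Averaging and letting $\epsilon\to0$ yields
$$1-\langle\eta^3\rangle\ge Hz. \tag{3.4}$$
In (2.5), the part of the integral over $(S,\infty)$ is at most $C\int_S^\infty Y$, uniformly in $t$. Apply (2.6) to the remaining terms, average, and use (3.4). Then let $S\to\infty$, which is allowed by Lemma 3.1. ∎

**Lemma 3.3 (Maximum principle).** *We have $z\ge0$.*

*Proof.* Choose a smooth $B_0>0$ on $J$, equal to $e^{\sqrt\omega|s|}$ for large $|s|$ and, in case (b), to $\log(1/s)$ near $0$. At infinity,
$$-\tfrac16(YB_0')'=\big(\tfrac\omega6+o(1)\big)YB_0,\qquad KB_0=o(YB_0),$$
so $\mathcal LB_0\ge0$ there.

In case (b), $\mathcal LB_0$ is bounded below near $0$. Indeed $HB_0=B_0+1$ there, and $(YB_0')'$ and the terms with $a_0,a_1$ are bounded. For $d=3$ we have $a_2=0$ and $N_\phi B_0\ge0$. For $d=2$ we have $N_\phi=\frac{\phi^2(0)}{2s}+O(s)$ by (2.1), and $a_2=\frac{\phi^2(0)}{2s^2}+O(1)$. Therefore
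$$\int_s^\infty a_2HB_0=\frac{\phi^2(0)}{2s}\log\frac1s+O(1)=N_\phi B_0+O(1).$$
Since $\mathcal L1=q$, the function $B=B_0+C$ satisfies $\mathcal LB\ge0$ on $J$ for $C$ large.

By Lemma 3.1, $f=z+\epsilon B$ tends to $+\infty$ at both ends of $J$. Suppose its minimum $f(s_0)$ is negative. Then
$$(N_\phi f-Kf)(s_0)\le q(s_0)f(s_0)<0 .$$
By continuity and $\mathcal Lf\ge0$ we get $(Yf')'<0$ near $s_0$, which is impossible at a minimum. So $f\ge0$. Let $\epsilon\to0$. ∎

**Lemma 3.4.** *For each $\epsilon>0$ there is $C=C(\epsilon,L)$ such that*
$$\langle\operatorname{dev}(u)\rangle\le\epsilon+C\liminf_{s\to+\infty}z(s).$$

*Proof.* Let $Q=q$ in case (a) and $Q=N_\phi$ in case (b). By (3.3) and $z\ge0$,
$$-\tfrac16(Yz')'+Qz\ge\langle D\rangle\ge0. \tag{3.5}$$
For large $s$ we have $0\le Q\le CY(\phi^{2\sigma}+s^{-3})$, so $Q/Y$ is integrable at $+\infty$.

Let $a$ range in a compact subset of $J$. Solve $(Y\psi')'=6Q\psi$ on $[a,\infty)$ with $\psi(a)=0$ and $Y\psi'(a)=1$. Then $Y\psi'$ increases, and
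$$\psi(s)\le Y\psi'(s)\int_a^sY^{-1}\le C\psi'(s).$$
Gronwall's inequality gives $1\le Y\psi'\le C_0$. In particular $\psi\to\infty$.

By (3.5) the Wronskian $Y(z\psi'-z'\psi)$ is nondecreasing, and it equals $z(a)$ at $a$. Hence
$$-(z/\psi)'\ge\frac{z(a)}{Y\psi^2}\ge\frac{z(a)\psi'}{C_0\psi^2}.$$
Integrating over $(s,\infty)$ and using $z\ge0$, we find $z(a)\le C_0z(s)$ for all $s>a$.

Take $g$ from Lemma 2.2. By (3.5), $\int g\langle D\rangle\le C\sup_{\operatorname{supp}g}z$, and this is at most $C\liminf_{s\to+\infty}z$. ∎

## §4 Proof of the theorems

### §4.1 Large solutions

In case (a) a Galilei transformation makes the momentum zero without changing $\kappa(u)$, Var or dev. In case (b) the momentum is already zero. We assume zero momentum from now on.

**Lemma 4.1.** *Let $u$ be admissible with $\sup_k\frac1{T_k}\int_0^{T_k}\operatorname{Var}(u)\,dt<\infty$. Then $E(u)\le0$, and $E(u)-E(\phi)\le C\langle\operatorname{dev}(u)\rangle$ with $C$ independent of $u$.*

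*Proof.* The variance is finite at one time, hence at all times, and the center of mass is constant. The variance identity is
$$\tfrac{d^2}{dt^2}\operatorname{Var}(u)=8\big(E(u)-W(u)\big),\qquad W(v)=\int\big(\tfrac d2P-F\big)(|v|^2)\,dx .$$
In particular $E(\phi)=W(\phi)$. Take $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. Two integrations by parts give
$$E(u)=\lim_k\frac1{T_k}\int\chi(t/T_k)W(u(t))\,dt .$$
We have $W\le0$. In case (b) this is $d\sigma<2$. In case (a), (H2) gives $(P-2F)'=\tau\beta'-2\beta\le0$.

So $E(u)\le0$, and Theorem 2.1 bounds $\|u(t)\|_{H^1}$ by a constant $L$ independent of $u$. On such functions $|W(v)-W(\phi)|\le C\operatorname{dev}(v)$. ∎

The following is a more precise form of Theorem 1.1(1).

**Theorem 4.2.** *Let $u$ be admissible with $\kappa(u)>0$. Then $\kappa(u)\le\sqrt\omega$. For every $\epsilon>0$ there is $C_\epsilon$, independent of $u$, such that*
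$$E(u)-E(\phi)\le\epsilon+C_\epsilon\Big(\frac{\sqrt\omega}{\kappa(u)}-1\Big).$$

*Proof.* Let $0<\kappa<\kappa(u)$, and fix $s_0$ at which $X$ is defined. The mass to the left of $X(t,s_0)$ is a positive constant, so (1.3) gives $X(t,s_0)\ge x(t)-C$. It also gives $\int_s^\infty Y\le Ce^{-2\kappa(X(t,s)-x(t))}$. Thus, uniformly in $t$,
$$X(t,s)-X(t,s_0)\le\frac{\sqrt\omega}\kappa s+o(s)\qquad(s\to+\infty).$$
Averaging (2.2) we obtain $\int_{s_0}^s(1+z/3)\le\frac{\sqrt\omega}\kappa s+o(s)$. With Lemma 3.3 this yields
$$0\le\liminf_{s\to+\infty}z\le3\Big(\frac{\sqrt\omega}\kappa-1\Big).$$
Let $\kappa\to\kappa(u)$. The variance is bounded by (1.3), so Lemmas 4.1 and 3.4 apply, with $L$ independent of $u$. ∎

*Proof of Theorem 1.1(1).* If $u$ is admissible, Theorem 4.2 gives $E(u)\le E(\phi)$. Then $u(0)=e^{i\gamma}\phi(\cdot-y)$ by Theorem 2.1. In case (b) a smaller mass is impossible: by scaling it is the mass of $\phi_{\omega'}$ for some $\omega'<\omega$, and Theorem 4.2 would give $\kappa(u)\le\sqrt{\omega'}$. ∎

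*Proof of Theorem 1.2.* Choose $T_k$ realizing the upper or the lower limit.

(1) Write $r=2+2\alpha$, so that $d\alpha\le3$. Then
$$\int_J|u|^rx^{d-1}dx=\int_JY\phi^{2\alpha}\theta^\alpha\eta^{(d-1)\alpha}ds .$$
The complement of a large compact set of $s$ corresponds to a set of $x$ carrying little mass. By interpolation and Sobolev embedding, its contribution is small uniformly in $t$. By (2.6), (3.4) and $Hz\ge0$, the average is therefore at most $\int_JY\phi^{2\alpha}(1-\frac\alpha3z)\,ds$. This proves the inequality. Equality forces $z\equiv0$, and then $\langle\operatorname{dev}(u)\rangle=0$ by Lemma 3.4.

(2) By (2.2), for $s'<s$,
$$\liminf_k\frac1{T_k}\int_0^{T_k}\big(X(t,s)-X(t,s')\big)^2dt\ge\Big(s-s'+\frac13\int_{s'}^sz\Big)^2 .$$
In case (a), $\operatorname{Var}(u)=\frac1{2M}\iint(X(s)-X(s'))^2Y(s)Y(s')\,ds\,ds'$. In case (b), $\operatorname{Var}(u)=|S^{d-1}|\int X^2Y\,ds$, and we use $X(s)\ge X(s)-X(s')$ with $s'\to0$.

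Fatou's lemma and $z\ge0$ give the inequality, and show that equality forces $z\equiv0$. In that case Lemmas 3.4 and 4.1 give $E(u)\le E(\phi)$, so $u$ has the form (1.2). The converse is clear. ∎

*Proof of Corollary 1.3.* Let $t_k\to\infty$. Along a subsequence, $u(t_k+t,\cdot+x(t_k))$ converges weakly to a solution $U(t)$, and $x(t_k+t)-x(t_k)\to y(t)$. Then $\|U(0)\|_2\le\|\phi\|_2$ and $|U(t,x)|\le Ce^{-\sqrt\omega|x-y(t)|}$. Apply Theorem 1.1(1). ∎

### §4.2 The gap in 1D

We prove Theorem 1.1(2). Let $d=1$ and
$$L_-=-\partial_x^2+\omega-\beta(\phi^2),\qquad L_+=L_--2\phi^2\beta'(\phi^2).$$
Their kernels are spanned by $\phi$ and $\phi'$ respectively. The point $0$ is isolated in the spectrum of the linearization. So there is $\lambda_0\in(0,\omega)$ such that
$$L_+a=-\lambda b,\qquad L_-b=-\lambda a \tag{4.1}$$
has no nonzero $L^2$ solution for $0<|\lambda|<\lambda_0$. Fix $0<\kappa_1<\kappa_2<\kappa_3<\sqrt\omega$ with
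$$\kappa_1^2>\omega-\lambda_0,\qquad \kappa_3<(1+\sigma)\kappa_1 .$$

The next lemma uses a positivity argument of the kind applied to embedded eigenvalues in [KS, CGP].

**Lemma 4.3.** *For real $\lambda\ne0$, (4.1) has no nonzero solution with $e^{\kappa_1|x|}(a,b)\in L^2$.*

*Proof.* We may assume that $\lambda\ge\lambda_0$, and that $(a,b)$ is real and either even or odd. Up to exponentially decaying coefficients, $a\pm b$ solves $f''=(\omega\pm\lambda)f$. We have $\omega-\lambda<\kappa_1^2$. By asymptotic integration of linear ODEs, the decay assumption therefore leaves only the fastest decaying solution at $+\infty$. After a normalization, both $a$ and $b$ are asymptotic to $e^{-\sqrt{\omega+\lambda}\,x}$.

Let $\psi=-\phi'$, which is positive on $(0,\infty)$. Then
$$(\phi b'-\phi'b)'=\lambda a\phi,\qquad (\psi a'-\psi'a)'=\lambda b\psi ,$$
and both Wronskians vanish at $+\infty$. So $b/\phi$ and $a/\psi$ are strictly decreasing on any half line $(x_0,\infty)$, $x_0\ge0$, on which $a,b>0$. Hence $a,b>0$ on all of $(0,\infty)$, with $b(0)>0$ and $b'(0)<0$. This contradicts parity. ∎

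The following estimate is a variant, for sources merely bounded in time, of the estimates with linear exponential weights in [KPV].

**Lemma 4.4.** *Let $0<\kappa<\kappa'$. Suppose that $iw_t+w_{xx}=G$ on $\mathbb R^2$, and that $(1+e^{\kappa'x})w$ and $(1+e^{\kappa'x})G$ belong to $L^\infty_tL^2_x$. Then*
$$\|e^{\kappa x}w\|_{L^\infty_tH^{1/2}_x}\le C\|(1+e^{\kappa'x})G\|_{L^\infty_tL^2_x}.$$

*Proof.* Normalize the norm on the right to be $1$. The transform $\hat w(t,p)=\int e^{-ipx}w\,dx$, with $p=\xi+i\varkappa$, is holomorphic for $0<\varkappa<\kappa'$ and bounded in $t$. It solves $\partial_t\hat w=-ip^2\hat w-i\hat G$, and $\operatorname{Re}(-ip^2)=2\varkappa\xi$. So for $\xi\ne0$,
$$|\hat w(t,p)|\le\int_{\mathbb R}e^{-2\varkappa|\xi||t-t'|}|\hat G(t',p)|\,dt'. \tag{4.2}$$
For $\varkappa=\kappa$ and $|\xi|\ge1$, the desired bound follows from Minkowski's inequality, because $\sup_{|\xi|\ge1}|\xi|^{1/2}e^{-2\kappa|\xi||t|}$ is integrable in $t$.

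For $|\xi|\le1$, choose $0<\varkappa_-<\kappa<\varkappa_+<\kappa'$. On the rectangle $|\xi|\le1$, $\varkappa_-\le\varkappa\le\varkappa_+$, (4.2) gives $|\hat w|\le C/|\xi|$. So $(p-i\varkappa_-)(p-i\varkappa_+)\hat w$ is bounded by a constant on the boundary, and hence inside. Thus $|\hat w(t,\xi+i\kappa)|\le C$. ∎

*Proof of Theorem 1.1(2).* Suppose there are solutions $u_k$ with the mass of $\phi$, not of the form (1.2), with $\kappa_3<\kappa(u_k)\to\sqrt\omega$. Take their momenta and centers of mass to be zero. Then (1.3) holds for $u_k$ with $\kappa=\kappa_3$ and $x(t)\equiv0$. By Theorems 4.2 and 2.1,
$$\inf_{\gamma,y}\|u_k(t)-e^{i\gamma}\phi(\cdot-y)\|_{H^1}\le\epsilon_k\to0\quad\text{for all }t. \tag{4.3}$$

For fixed $k$, $\operatorname{dev}(u_k(t))$ does not tend to $0$, by Lemma 4.1 and Theorem 2.1. Pass to a weak limit along times $t_j\to\infty$ at which it stays bounded below. The convergence is strong in $L^2$ by (1.3). We get a solution $U_k$ with the mass of $\phi$, center of mass $0$, and $\operatorname{dev}(U_k(0))>0$. It satisfies (4.3) and $\sup_{t\in\mathbb R}\|e^{\kappa_3|x|}U_k(t)\|_2<\infty$. Below, constants do not depend on $k$.

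*Step 1: the decay is uniform in $k$.* Let $y_k(t)$ be the translations in (4.3) for $U_k$, and let $\bar y=\sup_t|y_k(t)|$, which is finite. For $R\ge\bar y+R_0$,
$$\|U_k(t)\|_{H^1(x>R)}\le\delta:=\epsilon_k+\|\phi\|_{H^1(x>R_0)} .$$
Put $A(R)=\sup_t\|e^{\kappa_2(x-R)}U_k(t)\|_{L^2(x>R)}$. For $x>R$ we have $|U_k|^2\le CA(R)e^{-\kappa_2(x-R)}$, and so
$$|\beta(|U_k|^2)|\le CA(R)^\sigma e^{-\sigma\kappa_2(x-R)} .$$
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Apply Lemma 4.4 to $\chi(x)U_k(t,x+R)$ with $(\kappa,\kappa')=(\kappa_2,\kappa_3)$. This gives
$$A(R)\le C\delta+CA(R)^{1+\sigma}.$$
The function $A$ is continuous and tends to $0$ at infinity. So, for $R_0$ fixed large and $k$ large, $A(\bar y+R_0)\le2C\delta$. The same holds on the left, hence $\|e^{\kappa_2(|x|-\bar y)}U_k(t)\|_2\le C$.

Since the center of mass is $0$,
$$M|y_k(t)|=\Big|\int x\big(|U_k|^2-\phi^2(x-y_k(t))\big)dx\Big|\le C\epsilon_k(1+\bar y).$$
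So $\bar y\le C\epsilon_k$. In particular $|U_k(t,x)|^2\le Ce^{-\kappa_2|x|}$.

*Step 2: linearization.* Write $U_k=e^{i\gamma}(\phi+v_k)$ with $\gamma(t)=\arg\int U_k\phi\,dx$. Then $\operatorname{Im}\int v_k\phi=0$ and $\|v_k\|_{H^1}\le C\epsilon_k$. Also $n_k:=\sup_t\|v_k(t)\|_2>0$. With $f(u)=\beta(|u|^2)u$,
$$i\partial_tv_k+\partial_x^2v_k-\dot\gamma v_k=(\dot\gamma-\omega)\phi-\big(f(\phi+v_k)-f(\phi)\big).$$
Pairing with $\phi$ and taking real parts gives $|\dot\gamma-\omega|\le Cn_k$. By Step 1, $|f(\phi+v_k)-f(\phi)|\le Ce^{-\sigma\kappa_2|x|}|v_k|$.

Apply Lemma 4.4 to $e^{i\gamma}v_k(t,\pm x)$:
$$\sup_t\|\cosh(\kappa_2x)v_k\|_{H^{1/2}}\le Cn_k+C\sup_t\|e^{(\kappa_3-\sigma\kappa_2)|x|}v_k\|_2 .$$
Since $\kappa_3-\sigma\kappa_2<\kappa_2$, the part of the last norm with $|x|$ large can be absorbed on the left. Thus
$$\sup_t\|\cosh(\kappa_2x)v_k\|_{H^{1/2}}\le C\sup_t\|v_k\|_2. \tag{4.4}$$

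Translate in time so that $\|v_k(0)\|_2\ge n_k/2$. By (4.4), the equation and the Ascoli theorem, a subsequence of $v_k/n_k$ converges in $C_{loc}(\mathbb R,L^2)$ to $V_1+iV_2\ne0$. Here $V=(V_1,V_2)$ is real and $\sup_t\|e^{\kappa_2|x|}V\|_2<\infty$. Since $f$ is $C^1$,
$$\partial_tV_1=L_-V_2,\qquad \partial_tV_2=-L_+V_1-\alpha\phi,\qquad \alpha=-\frac1M\int V_1L_+\phi,\qquad\int V_2\phi=0. \tag{4.5}$$
The conditions on the mass and the center of mass give $\int V_1\phi=\int V_1x\phi=0$.

*Step 3: $V=0$.* The proof of (4.4) applies, with $(\kappa_1,\kappa_2)$ in place of $(\kappa_2,\kappa_3)$, to every real solution $\tilde V$ of (4.5) with $\sup_t\|e^{\kappa_2|x|}\tilde V\|_2<\infty$. Taking real and imaginary parts, we have for complex solutions too
$$\sup_t\|\cosh(\kappa_1x)\tilde V\|_{H^{1/2}}\le C\sup_t\|\tilde V\|_2. \tag{4.6}$$

Suppose that $\lambda\ne0$ lies in the support of the time Fourier transform of $V$. Convolving $V$ in time with Schwartz functions, we get nonzero such solutions with time spectrum in $[\lambda-1/j,\lambda+1/j]$. Normalize and translate them as in Step 2. By (4.6), a subsequence converges to a nonzero bounded solution with spectrum $\{\lambda\}$. This solution is $e^{i\lambda t}(A_1,A_2)$ with $e^{\kappa_1|x|}(A_1,A_2)\in L^2$.

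Let $\alpha_0=-\frac1M\int A_1L_+\phi$. Then $a=A_1$ and $b=iA_2+\alpha_0\phi/\lambda$ solve (4.1). By Lemma 4.3, $a=b=0$. Since $\int A_2\phi=0$, we get $A_1=A_2=0$, a contradiction.

So $V$ has time spectrum $\{0\}$. Being bounded, it is independent of $t$. Then $L_-V_2=0$, which gives $V_2=0$, and $V_1=\alpha\,\partial_\omega\phi+c\phi'$. By Lemma A.1, $\int V_1\phi=0$ forces $\alpha=0$. Finally $\int V_1x\phi=0$ forces $c=0$. This contradicts $V\ne0$. ∎

## Appendix A. Ground states in case (a): proof of Theorem 2.1

Put $\mathcal G(\tau)=F(\tau)/\tau$ and $h(\tau)=2P(\tau)/\tau^3$, so that $\mathcal G'=\tau h/2$. By (H2), $P>\frac13\tau^2\beta'$. Hence
$$h'=-6\tau^{-4}\big(P-\tfrac13\tau^2\beta'\big)<0 .$$
For $\|v\|_2\le\|\phi\|_2$, define $n\in H_0^1(0,M)$ by $n(m(s))=Y(s)\theta(s)$, and write $\bar n$ when $v=\phi$. Then
$$\|v'\|_2^2\ge\||v|'\|_2^2=\tfrac14\int_0^Mn'^2,\qquad \int F(|v|^2)\,dx=\int_0^M\mathcal G(n).$$
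Equation (2.1) reads $\bar n''+h(\bar n)\bar n=0$. So for $f$ of compact support,
$$\int\big(f'^2-h(\bar n)f^2\big)=\int\bar n^2\big((f/\bar n)'\big)^2\ge0 .$$
The inequality extends to $H_0^1$ by Hardy's inequality, since $\bar n\approx\min(m,M-m)$ and $|h(\bar n)|\le C\bar n^{-2}$.

Taking $f=\sin(\pi m/M)$ gives $h(\infty)<\pi^2/M^2$. So $\mathcal G(\tau)\le\frac{h_0}4\tau^2+C$ for some $0\le h_0<\pi^2/M^2$. With Poincaré's inequality this proves the $H^1$ bound.

Taking $f=n$ gives
$$E(v)\ge\int_0^M\Big(\tfrac14h(\bar n)n^2-\mathcal G(n)\Big)dm ,$$
with equality for $v=\phi$. The derivative of the integrand in $n$ is $\frac n2(h(\bar n)-h(n))$, so its only minimum is at $n=\bar n$. Hence $E(v)\ge E(\phi)$.

If $E(v_k)\to E(\phi)$, the $n_k$ are bounded in $H_0^1$, and by Fatou's lemma their only uniform limit point is $\bar n$. As in Lemma 2.2, $|v_k(\cdot+y_k)|\to\phi$ in $L^2$. Consequently $\|v_k'\|_2\to\|\phi'\|_2$. A weak limit $v$ of $v_k(\cdot+y_k)$ has $|v|=\phi$ and $\|v'\|_2\le\|\phi'\|_2$. So $v=e^{i\gamma}\phi$, and the convergence is strong. ∎

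**Lemma A.1.** *In case (a), $\frac d{d\omega}\|\phi_\omega\|_2^2>0$.*

*Proof.* As $L_+$ is invertible on even functions, $\phi_\omega$ belongs to a $C^1$ family with $L_+\partial_\omega\phi=-\phi$. Let $\tau_0=\phi^2(0)$. The first integral $\phi'^2=\omega\phi^2-F(\phi^2)$ gives $\omega=\mathcal G(\tau_0)$, and $\phi''(0)<0$ gives $\mathcal G'(\tau_0)>0$. Moreover
$$M=\int_0^{\tau_0}\frac{d\tau}{\sqrt{\mathcal G(\tau_0)-\mathcal G(\tau)}}=\int_0^1\Big(\frac12\int_y^1y'h(y'\tau_0)\,dy'\Big)^{-1/2}dy .$$
Since $h'<0$, we get $dM/d\tau_0>0$. ∎

## Appendix B. Proof of identity (2.8)

The function $w$ solves $iw_t+w_{xx}+\mathcal Vw=0$ on $J$, with $\mathcal V=\beta(|u|^2)+c_dx^{-2}$. We have $N_x=\rho\mathcal V_x$. For a smooth solution, with $j=\operatorname{Im}(\bar ww_x)$,
$$\mu_t=-2j,\qquad j_t=\big(\tfrac12\rho_{xx}-2|w_x|^2+N\big)_x. \tag{B.1}$$
Therefore
$$\dot I=\int\Phi'(\mu)\big(2\rho|w_x|^2-2j^2-\rho N-\tfrac12\rho\rho_{xx}\big)dx .$$
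Use $\rho|w_x|^2-j^2=\rho_x^2/4$ and integrate the last term by parts. This gives (2.8).

For an $H^1$ solution, let $w^\epsilon$ and $f^\epsilon$ be the mollifications in $x$ of $w$ and of $f=\mathcal Vw$. In case (b) only a fixed region $x\ge x_0>0$ is involved. In that region, or on $\mathbb R$ in case (a), $w$ and $f$ are continuous in time with values in $H^1$.

Repeat the computation for $iw^\epsilon_t+w^\epsilon_{xx}+f^\epsilon=0$. There are two changes. The term $N_x$ is replaced by $\operatorname{Re}(\bar w^\epsilon f^\epsilon_x-\bar f^\epsilon w^\epsilon_x)$, which tends to $N_x$ in $L^1$. The derivative $\mu_t$ gains the term $2\int_x^\infty\operatorname{Im}(\bar w^\epsilon f^\epsilon)$, which tends to $0$ uniformly because $\mathcal V$ is real. Both limits are locally uniform in $t$, and all the other terms of (2.8) are continuous on $H^1$. So (2.8) holds in the limit. ∎

## References

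[AC] M. A. Alejo, A. J. Corcho, *On the nonexistence of NLS breathers*, arXiv:2408.09862.

[BL] R. Benguria, M. Loss, *Connection between the Lieb–Thirring conjecture for Schrödinger operators and an isoperimetric problem for ovals on the plane*, Contemp. Math. 362 (2004).

[BO] H. Brezis, L. Oswald, *Remarks on sublinear elliptic equations*, Nonlinear Anal. 10 (1986).

[BP] V. Buslaev, G. Perelman, *Scattering for the nonlinear Schrödinger equation: states close to a soliton*, St. Petersburg Math. J. 4 (1993).

[C] S. Cuccagna, *A revision of "On asymptotic stability in energy space of ground states of NLS in 1D"*, arXiv (2007).

[Ca] T. Cazenave, *Semilinear Schrödinger equations*, Courant Lecture Notes 10 (2003).

[CGP] C. Collot, P. Germain, E. Pacherie, *Absence of embedded spectrum for nonlinear Schrödinger equations linearized around one dimensional ground states*, preprint.

[CGT] J. Colliander, M. Grillakis, N. Tzirakis, *Tensor products and correlation estimates with applications to nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 62 (2009).

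[CL] T. Cazenave, P.-L. Lions, *Orbital stability of standing waves for some nonlinear Schrödinger equations*, Comm. Math. Phys. 85 (1982).

[CM1] S. Cuccagna, M. Maeda, *The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$*, arXiv:2404.14287.

[CM2] S. Cuccagna, M. Maeda, *On the asymptotic stability of ground states of the pure power NLS on the line at 3rd and 4th order Fermi Golden Rule*, arXiv:2405.11763.

[Co] A. Comech, *Solutions with compact time spectrum to nonlinear Klein–Gordon and Schrödinger equations and the Titchmarsh theorem for partial convolution*, Arnold Math. J. 5 (2019).

[EKPV] L. Escauriaza, C. Kenig, G. Ponce, L. Vega, *Unique continuation for Schrödinger evolutions, with applications to profiles of concentration and traveling waves*, arXiv:1010.1906.

[KPV] C. Kenig, G. Ponce, L. Vega, *On unique continuation for nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 56 (2003).

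[KS] J. Krieger, W. Schlag, *Stable manifolds for all monic supercritical focusing nonlinear Schrödinger equations in one dimension*, J. Amer. Math. Soc. 19 (2006).

[Kw] M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).

[M1] Y. Martel, *Asymptotic stability of solitary waves for the 1D cubic-quintic Schrödinger equation with no internal mode*, Probab. Math. Phys. 3 (2022).

[M2] Y. Martel, *Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schrödinger equation*, Invent. Math. 237 (2024).

[MM] Y. Martel, F. Merle, *Asymptotic stability of solitons for subcritical generalized KdV equations*, Arch. Ration. Mech. Anal. 157 (2001).

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[SW] A. Soffer, M. Weinstein, *Multichannel nonlinear scattering for nonintegrable equations*, Comm. Math. Phys. 133 (1990).

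[Y] B. Yang, *Finite-time blowup for the 3D focusing cubic nonlinear Schrödinger equation*, arXiv:2611.40675.

[ZS] V. Zakharov, A. Shabat, *Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media*, Soviet Phys. JETP 34 (1972).
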